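\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{maincor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title[Decomposing algebraic correspondences]{Decomposing algebraic correspondences along critical orbits: geometric pieces and mateable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

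\begin{abstract}
We prove a converse to the combination theorems for algebraic correspondences. Up to commensurability, a correspondence whose critical points have finite isotropy is a free combination of finitely many geometric ones: groups of M\"obius maps, affine correspondences, and arithmetic Hecke correspondences. If it acts discontinuously somewhere, then it is built from Kleinian groups and finite holomorphic maps. An arbitrary correspondence is geometric unless the isotropy group of a critical point separates its generic orbit. It follows that a finitely generated group can be algebraically mated with a linearizable attracting basin only if it splits over a finite subgroup. The proof attaches a locally compact Galois group to the correspondence, cuts the generic orbit where the inertia of a critical point changes, and shows that the resulting pieces come from orbifold coverings.
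\end{abstract}


\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{intro_sec}

In 1929, Fatou proposed that Kleinian groups and iterated rational maps should be two instances of one theory, that of discontinuous groups of algebraic substitutions \cite{Fat29}. The resemblance he had noticed grew into Sullivan's dictionary \cite{Sul85}. The substitutions are now called \emph{algebraic correspondences}, and their dynamical study was taken up by Bullett and Penrose \cite{BP94,BP01}.

Beyond its two classical members, Fatou's class is known mostly through constructions. Bullett proved a Klein combination theorem for correspondences \cite{Bul00}. Rational maps were mated with the modular group, Hecke groups and genus zero orbifold groups in \cite{BP94,BL20,BLLM24,MM25,LLM24}, and with $(p,q,\infty)$-triangle groups in \cite{LMM26a,BLR26}. These examples have a common shape. They are generated by a few finite holomorphic maps subject to no relations, and the group involved is a free product of cyclic groups.

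There are also some converse statements. Luo, Mj and Mukherjee mate almost all Fuchsian lattices with polynomials by transcendental correspondences, and show that, for their notion of mating, algebraicity forces genus zero \cite{LMM26b}. Bullett, Lomonaco and Ratis Laude show that the matings they define with $(p,q,\infty)$-triangle groups are always compositions of two covering correspondences \cite[Theorem~B]{BLR26}. Both results start from a prescribed group and a prescribed notion of mating. This note addresses the question behind them: \emph{which relations can an algebraic correspondence satisfy at all?}

Let $X$ be a compact connected Riemann surface. An algebraic correspondence on $X$ is a compact curve $\fC\subset X\times X$ with no horizontal or vertical component. We are concerned with grand orbits, so we always add the inverse curve and assume that $\fC$ is symmetric. The following notions enter the main result.

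\begin{itemize}[leftmargin=8mm]
\item Every grand orbit is a graph whose edges are the pairs in $\fC$. All but countably many of these graphs are isomorphic to one graph, the \emph{generic orbit}. Its cycles are the relations satisfied by the branches of $\fC$.

\item A \emph{critical point} is an image in $X$ of a point of the normalization of $\fC$ at which one of the two projections ramifies.

\item A point $y$ has \emph{finite isotropy} if only finitely many irreducible components of the iterates of $\fC$ pass through $(y,y)$. For a rational map, this means that $y$ is not preperiodic.

\item The correspondence is \emph{discontinuous} if some non-empty open set meets every grand orbit in a finite set.

\item Correspondences on $X$ and $X'$ are \emph{commensurable} if there are finite holomorphic maps $X\leftarrow Z\to X'$ under which the two grand orbit relations have the same pullback.

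\item A correspondence is \emph{geometric} if it is commensurable to one that is unramified outside a finite invariant set. By uniformization and a theorem of Margulis, the geometric correspondences with infinite orbits come from groups of M\"obius maps, from affine maps of $\C$ (as do the power, Chebyshev and Latt\`es maps), or from commensurators of arithmetic Fuchsian groups.
\end{itemize}

Our argument has three steps.

\begin{enumerate}[leftmargin=8mm]
\item \textbf{Algebraic:} The functions along a generic orbit generate a field, on which a locally compact group $G$ acts. Every point of $X$ labels the vertices of the generic orbit by inertia subgroups of $G$, and the labels change only across critical edges (Section~\ref{galois_sec}).
\smallskip

\item \textbf{Complex analytic:} If all of these labelings are essentially constant, then the inertia generates a compact normal subgroup of $G$. Dividing by it turns the correspondence into an orbifold covering (Section~\ref{geometric_sec}).
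\smallskip

\item \textbf{Combinatorial:} A labeling that is not essentially constant cuts the generic orbit in two. For points of finite isotropy, these cuts are finite and can be organized into a tree (Section~\ref{cutting_sec}).
\end{enumerate}

Several of the ingredients have a history. The generic orbit and its automorphism group were studied by Krishnamoorthy \cite{Kri18}, and unramified correspondences by Mochizuki \cite{Moc98}. Recognizing an orbifold covering from ramification is the method of Ritt, and of Douady and Hubbard \cite{DH93}. Using the singularities of maps to build almost invariant sets parallels the work of Cantat and Cornulier on birational groups \cite{CC19}. The tree in the third step is Dunwoody's structure tree \cite{DD89}.

Free combinations and separation are defined in Section~\ref{cutting_sec}. Informally, in a free combination the generic orbit is a tree of orbits of the pieces, so that every relation comes from a single piece.

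\begin{mainthm}
Let $\fC$ be an algebraic correspondence on a compact Riemann surface.
\begin{enumerate}[leftmargin=8mm]
\item Either $\fC$ is geometric, or it has a critical point with infinite grand orbit whose isotropy group separates the generic orbit.

\item Suppose that every critical point with infinite grand orbit has finite isotropy. Then $\fC$ is a free combination of finitely many geometric correspondences. If $\fC$ is also discontinuous, then each of these is commensurable to a Kleinian group or to the identity map of a compact Riemann surface.
\end{enumerate}
\end{mainthm}

The hypothesis in part (2) cannot be dropped. Section~\ref{example_subsec} gives a discontinuous correspondence that is not a free combination of geometric ones. In Section~\ref{mating_sec}, we return to matings and prove the following statement, in which nothing is assumed about the critical points.

\begin{maincor}
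Suppose that $\fC$ acts as a finitely generated group $\Gamma$ on an invariant open set.
\begin{enumerate}[leftmargin=8mm]
\item If $\fC$ also contains the immediate basin of an attracting, but not superattracting, fixed point of a rational map, then $\Gamma$ splits over a finite subgroup.

\item If $\Gamma$ is a cocompact Fuchsian group or an acylindrical convex cocompact Kleinian group, then $\fC$ is commensurable to a Kleinian group. In particular, it contains no attracting or parabolic basin of a rational map.

\item If $\Gamma$ is a cusped Fuchsian lattice, then $\fC$ is a free combination of finite holomorphic maps.
\end{enumerate}
\end{maincor}

\section{The Galois group of a correspondence}\label{galois_sec}

\subsection{The generic orbit}\label{generic_subsec}

Let $K=\C(X)$, and fix an algebraic closure $\overline K$. A \emph{generic point} of $X$ is a $\C$-embedding $x:K\to\overline K$; equivalently, it is a non-constant $\overline K$-point of $X$. Two generic points $x,x'$ are \emph{adjacent} if $(x,x')$ is a $\overline K$-point of $\fC$. Let $\cG$ be the connected component of the resulting graph that contains the inclusion $o:K\to\overline K$. It is locally finite.

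Let $L\subset\overline K$ be the field generated by the fields $x(K)$, $x\in\cG$. Let $G$ be the group of $\C$-automorphisms of $L$ that preserve $\cG$ under post-composition.

\begin{lem}\label{galois_lem}
The extension $L/K$ is Galois. The group $G$ acts faithfully and transitively on the vertices of $\cG$, and the stabilizer of $o$ is $U:=\Gal(L/K)$.
\end{lem}

\begin{proof}
A $\C$-automorphism of $\overline K$ preserves adjacency. If it sends one vertex of $\cG$ to another, then it preserves $\cG$, and hence $L$. Applying this to automorphisms over $K$ shows that $L/K$ is Galois and that its Galois group is the stabilizer of $o$. For $x\in\cG$, the field $\overline K$ is an algebraic closure of $x(K)$. So $x$ extends to an automorphism of $\overline K$, which sends $o$ to $x$. The action is faithful by the definition of $L$.
\end{proof}

With the topology of pointwise convergence on $\cG$, the group $G$ is therefore totally disconnected, locally compact and compactly generated. The subgroup $U$ is compact and open.

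Let $V$ be any compact open subgroup of $G$. It has an open normal subgroup $V_0\subset U$. The fixed field $L^{V_0}$ is a finite extension of $K$, on which $V/V_0$ acts faithfully. Thus $L^V$ is the function field of a compact Riemann surface $X_V$, and $\Gal(L/L^V)=V$. We have $X_U=X$, and an inclusion $V'\subset V$ gives a finite holomorphic map $X_{V'}\to X_V$.

Each $g\in G$ identifies $X_{gVg^{-1}}$ with $X_V$, and so gives an irreducible correspondence
\begin{equation}\label{double_coset_eqn}
X_V\longleftarrow X_{V\cap gVg^{-1}}\longrightarrow X_V .
\end{equation}
The middle surface is the normalization of this correspondence, which determines and is determined by the double coset $VgV$. For $V=U$, these are precisely the irreducible components of the iterates of $\fC$.

Now let $G'\subset G$ be a compactly generated open subgroup, and let $V\subset G'$ be a compact open subgroup. Choose a finite symmetric set $S$ that generates $G'$ together with $V$. The union of the curves \eqref{double_coset_eqn}, for $g\in S$, is called a correspondence \emph{defined by $G'$}. Its generic orbit is the coset graph $G'/V$, in which $gV$ and $g'V$ are adjacent when $g^{-1}g'\in VSV$. In particular, $\fC$ is defined by $G$.

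\subsection{Places and inertia}\label{inertia_subsec}

A \emph{place} of $L$ is a valuation ring $\nu\subsetneq L$ containing $\C$. It lies over one point of each $X_V$, and $V$ acts transitively on the places over a given point. We write $D_\nu$ for the stabilizer of $\nu$ in $G$. All residue fields equal $\C$. So for $V'\subset V$, the local degree of $X_{V'}\to X_V$ at the point under $\nu$ is
\begin{equation}\label{local_degree_eqn}
[D_\nu\cap V:D_\nu\cap V'].
\end{equation}

Two points of $X_V$ are in the same grand orbit of a correspondence defined by $G'$ exactly when they lie under places in the same $G'$-orbit. Passing to $X_{V\cap V'}$ then shows that any two correspondences defined by $G'$ are commensurable.

We state the rest of this subsection for $(G,U)$. It applies verbatim to any pair $(G',V)$, with $D_\nu\cap G'$ in place of $D_\nu$.

For a vertex $x=g\cdot o$, let $\nu(x)\in X$ be the point under $g^{-1}\nu$, and set
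$$
I_\nu(x):=D_\nu\cap gUg^{-1}.
$$
This \emph{inertia group} is the label of $x$. The map $x\mapsto\nu(x)$ identifies the quotient graph $D_\nu\backslash\cG$ with the grand orbit of $y:=\nu(o)$, and we say that $x$ \emph{lies over} $\nu(x)$.

The component attached to $UgU$ passes through $(y,y)$ if and only if $UgU$ meets $D_\nu$. Hence $y$ has finite isotropy if and only if $D_\nu$ is compact. We call $D_\nu$ the \emph{isotropy group} of $y$, and of every point in its grand orbit.

For all but countably many $y$, the group $D_\nu$ is trivial. Indeed, each of the countably many non-diagonal components meets the diagonal in a finite set, and $L/K$ is ramified over only countably many points. This justifies calling $\cG$ the generic orbit.

A local branch of an iterate of $\fC$ at $(y,y')$ is a point of the normalization of one of its components. It is therefore given by a place $\nu$ and vertices $x,x'$ lying over $y,y'$. By \eqref{local_degree_eqn}, the local degrees of its two projections are the indices of $I_\nu(x)\cap I_\nu(x')$ in $I_\nu(x)$ and in $I_\nu(x')$. Consequently,
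\begin{equation}\label{unramified_eqn}
\text{the branch is a local homeomorphism}\iff I_\nu(x)=I_\nu(x').
\end{equation}

An edge $\{x,x'\}$ of $\cG$ is \emph{$\nu$-ramified} if $I_\nu(x)\neq I_\nu(x')$. A place is \emph{critical} if it has a ramified edge. The normalization of $\fC$ has finitely many ramification points, so \eqref{unramified_eqn} gives the following.

\begin{lem}\label{finite_ramification_lem}
There are finitely many $G$-orbits of critical places. The grand orbit of a critical place $\nu$ contains a critical point of $\fC$, and the $\nu$-ramified edges form finitely many $D_\nu$-orbits. \qed
\end{lem}

\subsection{Essential places}\label{essential_subsec}

Some critical points are artifacts of the surface $X$. For example, pushing a Kleinian group forward by a finite map creates critical points. The next definition discards these.

\begin{defn}\label{essential_def}
A place $\nu$ is \emph{inessential} if its grand orbit is finite, or if there is a group $J_\nu$ such that $I_\nu(x)=J_\nu$ for every vertex $x$ lying over a point outside some finite subset of the grand orbit. Otherwise $\nu$ is \emph{essential}.
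\end{defn}

The labeling of a non-critical place is constant, so essential places are critical.

\begin{lem}\label{inherit_lem}
Whether a place is essential for $G'$ does not depend on the choice of $V$. A place that is inessential for $G$ is inessential for every compactly generated open subgroup $G'$.
\end{lem}

\begin{proof}
Let $V'\subset V$ be compact open subgroups. By \eqref{local_degree_eqn},
\begin{equation}\label{change_of_level_eqn}
D_\nu\cap gV'g^{-1}=D_\nu\cap gVg^{-1},
\end{equation}
unless $X_{V'}\to X_V$ is ramified at the point under $g^{-1}\nu$. This map has finite fibers and finitely many ramification points. For a fixed $G'$, it sends the grand orbit of $\nu$ in $X_{V'}$ onto that in $X_V$. This proves the first claim. For the second, compare $U$ with $U\cap G'$, and note that the $G'$-orbit of $\nu$ is contained in its $G$-orbit.
\end{proof}

\section{When is a correspondence geometric?}\label{geometric_sec}

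\subsection{Unramified correspondences}\label{unramified_subsec}

Suppose that a correspondence is unramified on a Riemann surface $Y$, the complement of a finite invariant set in a compact surface. Each of its branches lifts to an automorphism of the universal cover $\widetilde Y$ that commensurates $\pi_1(Y)$. Let $\Lambda$ be the group generated by $\pi_1(Y)$ and these lifts. The orbits of $\Lambda$ project onto the grand orbits. There are three cases.

\begin{enumerate}[leftmargin=8mm]
\item If $Y$ is $\widehat\C$ or $\C$, then $\Lambda$ is a group of M\"obius maps.
\item If $Y$ is $\C^*$ or a torus, then $\Lambda$ is a group of affine maps of $\C$.
\item If $Y$ is hyperbolic, then either $\pi_1(Y)$ has finite index in $\Lambda$ and all grand orbits are finite, or $\pi_1(Y)$ is arithmetic and we have a union of Hecke correspondences.
\end{enumerate}

The last case uses the theorem of Margulis that a lattice in $\mathrm{PSL}_2(\mathbb{R})$ of infinite index in its commensurator is arithmetic \cite[Chapter~IX]{Mar91} (cf.\ \cite{Moc98}).

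\begin{lem}\label{discontinuous_lem}
A discontinuous geometric correspondence is commensurable to a Kleinian group or to the identity map of a compact Riemann surface.
\end{lem}

\begin{proof}
Discontinuity passes to commensurable correspondences, so we may work on $Y$. Some open subset of $\widetilde Y$ meets every $\Lambda$-orbit in a finite set, so $\Lambda$ is discrete. This settles the cases $Y=\widehat\C$ and $Y=\C$.

If $Y$ is hyperbolic or a torus, then $\pi_1(Y)$ has finite covolume, and hence finite index in $\Lambda$. The generic orbit is then finite, the group $G$ is compact, and the correspondence is commensurable to the identity map of $X_G$.

If $Y=\C^*\cong\C/\Z$, then every element of $\Lambda$ has the form $\zeta\mapsto a\zeta+b$ with $a$ rational. The group $\Lambda$ contains the translations by $a^n$ for all $n\in\Z$, so $a=\pm1$. Thus $\Lambda$ normalizes $\Z$ and descends to a discontinuous group of M\"obius maps of $\C^*$.
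\end{proof}

\subsection{Removing inessential ramification}\label{removing_subsec}

We need a variant of Dietzmann's lemma (see \cite{Wan71} for related statements).

\begin{lem}\label{dietzmann_lem}
Let $B$ be a subset of a group that is invariant under conjugation and inversion. If $B$ is contained in a union of subgroups $C_1,\dots,C_k$, then the subgroup generated by $B$ is contained in the product set $C_1C_2\cdots C_k$.
\end{lem}

\begin{proof}
The \emph{type} of $b\in B$ is the least $i$ with $b\in C_i$. Given a product of $n$ elements of $B$, choose among all its expressions $b_1\cdots b_n$ one whose sequence of types is lexicographically least. Suppose that $b_{j+1}$ had smaller type than $b_j$. Replacing $b_jb_{j+1}$ by $b_{j+1}\,(b_{j+1}^{-1}b_jb_{j+1})$ would then give a smaller sequence. So the types are non-decreasing.
\end{proof}

\begin{theorem}\label{geometric_thm}
Let $G'\subset G$ be a compactly generated open subgroup. The correspondences defined by $G'$ are geometric if and only if no place is essential for $G'$.
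\end{theorem}

\begin{proof}
To lighten the notation, we write $G,U,\cG,\fC$ for $G'$, a compact open subgroup of it, a coset graph, and the associated correspondence. We will not use that the action on the coset graph is faithful.

Suppose that $\fC$ is commensurable, through $X\leftarrow Z\to X'$, to a correspondence $\fC'$ that is unramified outside a finite invariant set $E'$. Each irreducible curve in $Z\times Z$ lying over a component of an iterate of $\fC$ also lies over a component of an iterate of $\fC'$, as the latter are countable in number. Let $F\subset X$ be the image of the finite subset of $Z$ formed by the ramification points of the two maps and the preimage of $E'$. Every branch of an iterate of $\fC$ between two points outside $F$ is a local homeomorphism. By \eqref{unramified_eqn}, all places are inessential.

Conversely, assume that no place is essential. Let $\mathcal E$ be the set of critical places with finite grand orbit. It is $G$-invariant, and by Lemma~\ref{finite_ramification_lem} it lies over a finite subset of each $X_V$. For $\nu\notin\mathcal E$, let $J_\nu$ be the constant value of $I_\nu$ if $\nu$ is not critical, and the group from Definition~\ref{essential_def} otherwise. Then $J_{g\nu}=gJ_\nu g^{-1}$.
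\smallskip

\noindent\textbf{The groups $J_\nu$ lie in a compact normal subgroup.} We claim that there is an $R$ such that, for each $\nu\notin\mathcal E$, every vertex is within distance $R$ of a vertex fixed by $J_\nu$.

If $\nu$ is not critical, then $J_\nu$ fixes all vertices. If $\nu$ is critical, then $J_\nu$ fixes all vertices outside finitely many $D_\nu$-orbits. The set of vertices outside these orbits is $D_\nu$-invariant, and it is non-empty because the grand orbit is infinite. So each of the finitely many remaining orbits is at bounded distance from it. There are finitely many $G$-orbits of critical places, and the claim follows.

The set $B:=\bigcup_{\nu\notin\mathcal E}J_\nu$ is invariant under conjugation and inversion. By the claim, it is covered by the stabilizers of the finitely many vertices within distance $R$ of $o$. These stabilizers are compact. By Lemma~\ref{dietzmann_lem}, the closure $N$ of the subgroup generated by $B$ is a compact normal subgroup of $G$.
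\smallskip

\noindent\textbf{The quotient is an orbifold.} Let $W:=UN$, a compact open subgroup. For $\nu\notin\mathcal E$, let $M_\nu$ be the image of $D_\nu\cap W$ in $W/N$.

The group $J_\nu$ equals $I_\nu(x)$ for some vertex $x$, so it is open in $D_\nu$. It is also contained in $N\subset W$. Hence it has finite index in the compact group $D_\nu\cap W$, and $M_\nu$ is finite.

Moreover, $M_\nu$ is trivial whenever $I_\nu(o)=J_\nu$ and $X_U\to X_W$ is unramified at $\nu(o)$. Indeed, in that case \eqref{local_degree_eqn} gives $D_\nu\cap W=D_\nu\cap U=J_\nu\subset N$. These two conditions fail over only finitely many points of $X_U$. So the non-trivial groups $M_\nu$ fall into finitely many conjugacy classes in $W/N$.
\smallskip

\noindent\textbf{A finite cover is unramified.} Since $W/N$ is profinite, there is an open normal subgroup $W'$ of $W$, containing $N$, such that $W'/N$ meets every $M_\nu$ trivially. Thus $D_\nu\cap W'\subset N$ for all $\nu\notin\mathcal E$. The set $\mathcal E$ is invariant and $N$ is normal, so
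$$
D_\nu\cap gW'g^{-1}=D_\nu\cap N\qquad\text{for all } g\in G,\ \nu\notin\mathcal E.
$$
By \eqref{unramified_eqn}, a correspondence defined by $G$ on $X_{W'}$ is unramified outside the finite invariant set under $\mathcal E$. It is commensurable to $\fC$.
\end{proof}

\section{Cutting along critical orbits}\label{cutting_sec}

\subsection{Essential places separate}\label{separation_subsec}

Let $D$ be a closed subgroup of $G$. A set of vertices is \emph{$D$-deep} if it meets infinitely many $D$-orbits. As $\cG$ is locally finite, this means that it contains vertices arbitrarily far from $D\cdot o$. We say that $D$ \emph{separates the generic orbit} if removing finitely many $D$-orbits of edges from $\cG$ leaves at least two $D$-deep components. For compact $D$, this says that $\cG$ has more than one end.

\begin{prop}\label{separation_prop}
If $\nu$ is essential, then $D_\nu$ separates the generic orbit.
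\end{prop}

\begin{proof}
Remove the $\nu$-ramified edges. They form finitely many $D_\nu$-orbits by Lemma~\ref{finite_ramification_lem}, and $I_\nu$ is constant on each component of what remains.

Every component contains an endpoint of a removed edge, so the components form finitely many $D_\nu$-orbits. Hence the components that are not deep lie, all together, over finitely many points of the grand orbit. The grand orbit is infinite, so there is a deep component. If $I_\nu$ took the same value on all deep components, then $\nu$ would be inessential. So there are at least two of them.
\end{proof}

\subsection{Free combinations}\label{free_subsec}

\begin{defn}\label{free_def}
Suppose that $G$ acts without inversions on a tree, with finitely many orbits of edges and compact open edge stabilizers. Choose a vertex $v$ in each orbit, and a correspondence $\fC_v$ defined by its stabilizer $G_v$. We then say that $\fC$ is a \emph{free combination} of the \emph{pieces} $\fC_v$. If every $G_v$ is compact, we say that $\fC$ is a \emph{free combination of finite holomorphic maps}.
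\end{defn}

The tree is allowed to be a point. The groups $G_v$ are open. They are also compactly generated, by the usual normal form argument: $G_v$ is generated by finitely many adjacent edge groups and by the finitely many elements of $G_v$ that occur in normal forms of a set generating $G$ over an edge group.

Here is what the definition means on the level of surfaces. Each edge $e$ gives a compact Riemann surface $X_{G_e}$, joined by finite correspondences to the surfaces that carry the two adjacent pieces. Up to commensurability, $\fC$ is generated by the pieces and these joins. By Bass--Serre theory \cite{Ser80}, they satisfy no further relations.

If $G_v$ is compact, then the piece is the identity map of $X_{G_v}$, and the joins are the finite maps $X_{G_e}\to X_{G_v}$. For example, a rational map $f$ corresponds to one vertex and one loop, carrying the maps $\mathrm{id}$ and $f$. The pair of rational maps $P,Q$ in \cite{LMM26a} corresponds to one edge joining two vertices.

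We will use Dunwoody's structure trees in the following form (see \cite[Theorem~II.2.20]{DD89}, and \cite{TW93} for the finiteness of the number of orbits). A \emph{$k$-cut} of a graph is a set of vertices joined to its complement by at most $k$ edges.

\begin{theorem}\label{dunwoody_thm}
Let $G$ act transitively on the vertices of a connected locally finite graph $\cG$, and let $k\geq1$. There are a $G$-tree $\cT$ with finitely many orbits of edges and an equivariant map $\phi$ from the vertices of $\cG$ to those of $\cT$ with the following properties.
\begin{enumerate}[leftmargin=8mm]
\item The $\phi$-preimages of the half-trees of $\cT$ are distinct, non-empty, proper $k$-cuts.
\item Every $k$-cut is a finite Boolean combination of these preimages.
\end{enumerate}
\end{theorem}

In our setting, the edge stabilizers of $\cT$ are compact and open, since they are the stabilizers of cuts with finite non-empty edge boundary. If $G$ inverts some edges, we subdivide them.

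\subsection{The decomposition}\label{decomposition_subsec}

The next result holds for every correspondence.

\begin{theorem}\label{decomposition_thm}
The correspondence $\fC$ is a free combination of pieces $\fC_v$ such that every place that is essential for some $G_v$ is essential for $G$ and has non-compact isotropy group in $G$.
\end{theorem}

\begin{proof}
If $D_\nu$ is compact, then there are finitely many $\nu$-ramified edges. By Lemma~\ref{finite_ramification_lem}, their number is bounded by some $k\geq 1$ independent of $\nu$. Apply Theorem~\ref{dunwoody_thm} with this $k$, and fix a vertex $v$ of $\cT$.

We first show that, for each edge $e$ of $\cT$, the map $\phi$ sends all but finitely many points of $G_v\cdot o$ into the half-tree at $e$ that contains $v$. This is clear if $\phi(o)=v$. Otherwise, let $e_0$ be the first edge on the path from $v$ to $\phi(o)$, and let $e_1$ be the first edge on the path from $v$ through $e$. If $g\in G_v$ and $\phi(g\cdot o)$ lies beyond $e$, then $ge_0=e_1$. The elements with this property lie in one coset of a compact group, so they give finitely many vertices $g\cdot o$.

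By part (2) of Theorem~\ref{dunwoody_thm}, it follows that every $k$-cut either contains all but finitely many points of $G_v\cdot o$, or contains only finitely many of them.

Now let $\nu$ be a place with $D_\nu$ compact. If $G_v\cdot o$ is finite, then the grand orbit of $\nu$ under $G_v$ is finite, and $\nu$ is inessential for $G_v$. So assume that $G_v\cdot o$ is infinite. Removing the $\nu$-ramified edges divides $\cG$ into finitely many components, each of which is a $k$-cut. One of them therefore contains all but finitely many points of $G_v\cdot o$, and $I_\nu$ is constant on it. Applying \eqref{change_of_level_eqn} to $U\cap G_v\subset U$, we conclude that $\nu$ is inessential for $G_v$.

Finally, places that are inessential for $G$ are inessential for $G_v$ by Lemma~\ref{inherit_lem}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
(1) If $\fC$ is not geometric, then Theorem~\ref{geometric_thm} provides an essential place. Its grand orbit is infinite and contains a critical point. Its isotropy group separates the generic orbit by Proposition~\ref{separation_prop}.

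(2) By hypothesis, every essential place has compact isotropy group. So the pieces given by Theorem~\ref{decomposition_thm} have no essential places, and they are geometric by Theorem~\ref{geometric_thm}.

The grand orbits of $G_v$ on $X_{U\cap G_v}$ project into grand orbits of $\fC$ under a finite map. Hence, if $\fC$ is discontinuous, so is each piece, and Lemma~\ref{discontinuous_lem} applies.
\end{proof}

\subsection{An example with infinite isotropy}\label{example_subsec}

We amalgamate two closed surface groups along an axis, as in Maskit's combination theorem \cite{Mas88}, except that their spheres are identified by the map $w=z^2$.

Let $\Gamma_0$ be a torsion-free cocompact Fuchsian group acting on the upper half of the $z$-plane. We assume that it is normalized by $z\mapsto-\overline z$, and that it contains $z\mapsto\lambda z$, $\lambda>1$, as a primitive element representing a simple closed geodesic. The double of a one-holed torus provides such a group for each $\lambda$. Then $z\mapsto-z$ normalizes $\Gamma_0$, and we let $\Gamma_1$ be the group generated by $\Gamma_0$ and this involution.

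Let $\Gamma_2$ be a torsion-free cocompact Fuchsian group acting on the right half of the $w$-plane, in which $w\mapsto\lambda^2w$ is primitive and represents a simple closed geodesic.

Define $\fC$ on the $w$-sphere as the union of the graphs of finitely many generators of $\Gamma_2$ and the curves $\{(z^2,\gamma(z)^2)\}$, where $\gamma$ runs over finitely many generators of $\Gamma_1$.

\begin{prop}\label{example_prop}
If $\lambda$ is close to $1$, then $\fC$ is discontinuous, but it is not a free combination of geometric correspondences.
\end{prop}

\begin{proof}
\noindent\textbf{Discontinuity.} Consider the sectors
$$
A_1:=\{|\arg w-\pi|<5\pi/6\},\qquad A_2:=\{|\arg w|<\pi/3\},
$$
which cover $\C^*$. Take $\lambda$ close to $1$. By the collar lemma, every element of $\Gamma_2$ other than a power of $w\mapsto\lambda^2w$ sends $A_2$ into $\C^*-A_2\subset A_1$. Likewise, every element of $\Gamma_1$ other than the maps $z\mapsto\pm\lambda^nz$ sends the preimage of $A_1$ into the preimage of $\C^*-A_1\subset A_2$.

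A chain of branches of $\fC$ reduces either to a power of $w\mapsto\lambda^2w$, or to an alternating word in elements of these two kinds. An alternating word moves $A_1\cap A_2$ off itself. So a small disk in $A_1\cap A_2$ meets each grand orbit at most once.
\smallskip

\noindent\textbf{The correspondence is not geometric.} Let $\gamma\in\Gamma_1$ satisfy $\gamma(0)\neq0,\infty$, and let $\delta\in\Gamma_2$. The curve $z\mapsto(\delta(z^2),\gamma(z)^2)$ is a component of an iterate of $\fC$. At $z=0$, it gives a branch from $\delta(0)$ to $\gamma(0)^2$ that is not a local homeomorphism. Both points can be chosen outside any given finite set. By \eqref{unramified_eqn}, the places over $0$ are essential. So $\fC$ is not geometric, by Theorem~\ref{geometric_thm}.
\smallskip

\noindent\textbf{The correspondence does not split.} The field $L$ contains $z$, since it contains both $z^2$ and $\gamma(z)^2$. Let $G_1$ be the group of elements of $G$ that act on $\C(z)$ by a substitution from $\Gamma_1$. Let $G_2$ be the group of those that act on $\C(w)$ by a substitution from $\Gamma_2$. Every such substitution extends to an element of $G$, as in the proof of Lemma~\ref{galois_lem}.

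The open subgroups $G_1,G_2$ generate $G$. Each is an extension of a one-ended discrete group by a compact group. Their intersection contains lifts of all the maps $z\mapsto\lambda^nz$, so it is not compact.

Let $G$ act on a tree with compact open edge stabilizers. Being one-ended, each $G_i$ fixes a vertex (see \cite{KM08}). The two vertices coincide, since otherwise $G_1\cap G_2$ would fix an edge. So $G$ fixes a vertex, and the corresponding piece is commensurable to $\fC$.
\end{proof}

\section{Which groups can be mated?}\label{mating_sec}

\subsection{The group side and the map side}\label{sides_subsec}

We say that $\fC$ \emph{acts as} a finitely generated group $\Gamma$ on a non-empty, totally invariant open set $T$ in either of the following situations.

\begin{enumerate}[(a),leftmargin=8mm]
\item The group $\Gamma$ is Kleinian, and there is a conformal isomorphism from $T$ to an invariant open subset of its domain of discontinuity that carries $\fC|_T$ to the union of the graphs of a generating set.

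\item The group $\Gamma$ is Fuchsian, $T$ is a finite union of simply connected domains, and there is a holomorphic map $\pi:T\to\D/\Gamma$ whose fibers are the grand orbits and which is an orbifold universal covering on each component.
\end{enumerate}

The first is the setting of \cite{BP94,BLLM24,LMM26a}, and the second is that of \cite{MM25}. In both, $\fC$ is discontinuous.

\begin{lem}\label{qi_lem}
If $\fC$ acts as $\Gamma$ on $T$, then the generic orbit is quasi-isometric to $\Gamma$.
\end{lem}

\begin{proof}
Choose $y\in T$ outside a countable set, so that its grand orbit is isomorphic to $\cG$ and avoids the fixed points and cone points of $\Gamma$. In case (a), this grand orbit is a Cayley graph of $\Gamma$.

In case (b), a local branch of $\fC$ commutes with $\pi$. It therefore extends to an isomorphism of coverings between two components of $T$, and the graph of this isomorphism lies in $\fC$ by the identity principle. Hence path lifting defines an action of $\Gamma$ on the grand orbit of $y$ by graph automorphisms. This action is free, with one orbit for each component of $T$. The \v{S}varc--Milnor lemma completes the proof.
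\end{proof}

Let $\cA$ be an invariant attracting or parabolic Fatou component of a rational map $P$ of degree at least two. We say that $\fC$ \emph{contains} $\cA$ if there is a conformal embedding of $\cA$ in $X$ such that
\begin{itemize}[leftmargin=8mm]
\item the graph of $P|_\cA$ lies in an iterate of $\fC$, and
\item two points of $\cA$ are in the same grand orbit of $\fC$ only if they are in the same grand orbit of $P$.
\end{itemize}
We impose no condition on the rest of $X$.

\subsection{Obstructions to mateability}\label{obstruction_subsec}

Part (2) of the Corollary uses a standard argument from quasi-isometric rigidity (cf.\ \cite{Fur01}), applied here to the Galois group. It relies on the theorem of Ker\'ekj\'art\'o that a compact group of homeomorphisms of the circle or of the $2$-sphere is conjugate to a group of orthogonal transformations (see \cite{Kol06}).

\begin{proof}[Proof of the Corollary]
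(1) Let $\cA$ be the basin, and let $\kappa:\cA\to\C$ be its Koenigs function. There is a critical point $c\in\cA$ with $\kappa(c)\neq0$, and its forward orbit is infinite (see \cite[\S8]{Mil06}). Choose a backward orbit $(c_{-n})_{n\geq0}$ of $c$ in $\cA$. Its points are distinct.

For $m\geq1$, the map $P^{n+m}$ gives a branch from $c_{-n}$ to $P^m(c)$ that is not a local homeomorphism. Both points leave every finite set as $n,m\to\infty$. By \eqref{unramified_eqn}, the places over $c$ are essential.

A small disk around $\kappa(c)$ contains no two distinct points whose ratio is a power of the multiplier. So there are a neighborhood of $c$ and a number $M$ such that this neighborhood meets each grand orbit of $P$, and hence of $\fC$, in at most $M$ points. If more than $M$ components of iterates passed through $(c,c)$, then a generic point near $c$ would have more than $M$ distinct images in this neighborhood. Thus $c$ has finite isotropy.

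By Proposition~\ref{separation_prop}, the generic orbit has more than one end. So does $\Gamma$, by Lemma~\ref{qi_lem}. Stallings' theorem \cite{Sta71} now shows that $\Gamma$ splits non-trivially over a finite subgroup.
\smallskip

(2) By Lemma~\ref{qi_lem}, the graph $\cG$ is Gromov hyperbolic, and its boundary is a circle or a Sierpi\'nski carpet. The group $G$ acts continuously on this boundary. In the case of a carpet, collapsing each peripheral circle to a point gives a $2$-sphere \cite{Why58}, on which the homeomorphism group of the carpet acts faithfully.

The image of $U$ is therefore a profinite group of homeomorphisms of a circle or a sphere. By Ker\'ekj\'art\'o's theorem it is a Lie group, so it is finite. Hence the kernel $N$ of the action of $G$ on the boundary is open. It is also compact, since an isometry that fixes three boundary points moves $o$ by a bounded amount.

The discrete group $G/N$ acts faithfully on $X_N$ by automorphisms, and its orbits are the grand orbits of a correspondence commensurable to $\fC$. This group is quasi-isometric to $\Gamma$, so it is not virtually abelian. Thus $X_N$ is a sphere. As $\fC$ is discontinuous, $G/N$ is a Kleinian group.

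Finally, each double coset $UgU$ contains at most $[UN:U]\,[UN:N]$ cosets of $U$. So the irreducible components of the iterates of $\fC$ have bounded bidegree. If $\fC$ contained a basin $\cA$ of $P$, then the graph of $P^n|_\cA$ would lie in a single component, and $P^n:\cA\to\cA$ has degree at least $2^n$. This is impossible for large $n$.
\smallskip

(3) A cusped Fuchsian lattice is virtually free, so $\cG$ is quasi-isometric to a tree by Lemma~\ref{qi_lem}. A compactly generated totally disconnected locally compact group whose coset graph is quasi-isometric to a tree is the fundamental group of a finite graph of compact open subgroups \cite[\S3]{KM08}. By Definition~\ref{free_def}, this is the assertion.
\end{proof}

\begin{remark}
1) The proof of part (1) of the Corollary uses only a ramified branch at a point of finite isotropy whose forward and backward orbits are infinite. It applies equally to critical points in the Julia set that have these properties.

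2) Parts (1) and (2) of the Corollary make no assumption on how the group and the map are glued, and they apply to Kleinian groups that are not Fuchsian. For cusped Fuchsian lattices, they give no obstruction, and do not recover the genus zero condition of \cite{LMM26b}.

3) When an essential critical point has infinite isotropy, we obtain only a separation of the generic orbit. We do not know whether $G$ must then split over subgroups of isotropy groups, with geometric vertex groups. A positive answer for discontinuous correspondences would be the counterpart, in Fatou's theory, of cutting a $3$-manifold along disks and annuli.
\end{remark}

\begin{thebibliography}{BLLM24}

\bibitem[Bul00]{Bul00} S.~Bullett, \emph{A combination theorem for covering correspondences and an application to mating polynomial maps with Kleinian groups}, Conform. Geom. Dyn. \textbf{4} (2000).

\bibitem[BL20]{BL20} S.~Bullett and L.~Lomonaco, \emph{Mating quadratic maps with the modular group II}, Invent. Math. \textbf{220} (2020).

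\bibitem[BLLM24]{BLLM24} S.~Bullett, L.~Lomonaco, M.~Lyubich, and S.~Mukherjee, \emph{Mating parabolic rational maps with Hecke groups}, arXiv:2407.14780.

\bibitem[BLR26]{BLR26} S.~Bullett, L.~Lomonaco, and M.~Ratis Laude, \emph{Matings between compositions of rational maps and free products of finite cyclic groups}, arXiv:2607.14364.

\bibitem[BP94]{BP94} S.~Bullett and C.~Penrose, \emph{Mating quadratic maps with the modular group}, Invent. Math. \textbf{115} (1994).

\bibitem[BP01]{BP01} S.~Bullett and C.~Penrose, \emph{Regular and limit sets for holomorphic correspondences}, Fund. Math. \textbf{167} (2001).

\bibitem[CC19]{CC19} S.~Cantat and Y.~de~Cornulier, \emph{Commensurating actions of birational groups and groups of pseudo-automorphisms}, J. \'Ec. polytech. Math. \textbf{6} (2019).

\bibitem[DD89]{DD89} W.~Dicks and M.~J.~Dunwoody, \emph{Groups acting on graphs}, Cambridge University Press, 1989.

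\bibitem[DH93]{DH93} A.~Douady and J.~H.~Hubbard, \emph{A proof of Thurston's topological characterization of rational functions}, Acta Math. \textbf{171} (1993).

\bibitem[Fat29]{Fat29} P.~Fatou, \emph{Notice sur les travaux scientifiques de M.~P.~Fatou}, Paris, 1929.

\bibitem[Fur01]{Fur01} A.~Furman, \emph{Mostow--Margulis rigidity with locally compact targets}, Geom. Funct. Anal. \textbf{11} (2001).

\bibitem[Kol06]{Kol06} B.~Kolev, \emph{Sous-groupes compacts d'hom\'eomorphismes de la sph\`ere}, Enseign. Math. \textbf{52} (2006).

\bibitem[Kri18]{Kri18} R.~Krishnamoorthy, \emph{Correspondences without a core}, Algebra Number Theory \textbf{12} (2018).

\bibitem[KM08]{KM08} B.~Kr\"on and R.~G.~M\"oller, \emph{Analogues of Cayley graphs for topological groups}, Math. Z. \textbf{258} (2008).

\bibitem[LLM24]{LLM24} Y.~Luo, M.~Lyubich, and S.~Mukherjee, \emph{A general dynamical theory of Schwarz reflections, B-involutions, and algebraic correspondences}, arXiv:2408.00204.

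\bibitem[LMM26a]{LMM26a} Y.~Luo, M.~Mj, and S.~Mukherjee, \emph{Combining cusped triangle groups with Blaschke products: commensurable matings}, arXiv:2607.07886.

\bibitem[LMM26b]{LMM26b} Y.~Luo, M.~Mj, and S.~Mukherjee, \emph{Mateability of Fuchsian lattices with polynomials, and failure of algebraicity}, arXiv:2611.25006.

\bibitem[Mar91]{Mar91} G.~A.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Mas88]{Mas88} B.~Maskit, \emph{Kleinian groups}, Springer, 1988.

\bibitem[Mil06]{Mil06} J.~Milnor, \emph{Dynamics in one complex variable}, third edition, Princeton University Press, 2006.

\bibitem[MM25]{MM25} M.~Mj and S.~Mukherjee, \emph{Matings, holomorphic correspondences, and a Bers slice}, arXiv:2304.12699.

\bibitem[Moc98]{Moc98} S.~Mochizuki, \emph{Correspondences on hyperbolic curves}, J. Pure Appl. Algebra \textbf{131} (1998).

\bibitem[Ser80]{Ser80} J.-P.~Serre, \emph{Trees}, Springer, 1980.

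\bibitem[Sta71]{Sta71} J.~Stallings, \emph{Group theory and three-dimensional manifolds}, Yale University Press, 1971.

\bibitem[Sul85]{Sul85} D.~Sullivan, \emph{Quasiconformal homeomorphisms and dynamics I}, Ann. of Math. \textbf{122} (1985).

\bibitem[TW93]{TW93} C.~Thomassen and W.~Woess, \emph{Vertex-transitive graphs and accessibility}, J. Combin. Theory Ser. B \textbf{58} (1993).

\bibitem[Wan71]{Wan71} S.~P.~Wang, \emph{Compactness properties of topological groups}, Trans. Amer. Math. Soc. \textbf{154} (1971).

\bibitem[Why58]{Why58} G.~T.~Whyburn, \emph{Topological characterization of the Sierpi\'nski curve}, Fund. Math. \textbf{45} (1958).

\end{thebibliography}

\end{document}
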